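# The second-order term in the sum capacity of the K-user Gaussian interference channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every K ≥ 3 and almost every constant channel matrix, the sum capacity of the K-user Gaussian interference channel falls short of its K/2 degrees-of-freedom approximation by Θ((log P)^{1−1/((K−1)(K−2))}). For three users the loss is Θ(√log P). The converse holds for arbitrary codes. It combines pigeonhole selection from a pool of virtual relays with a new dimension-free entropy inequality. The same inequality determines the order of the channel diversity needed for vector space interference alignment.

## 1. Introduction

Let 𝔽 be ℝ or ℂ, and let β = dim_ℝ 𝔽. Logarithms are to base 2. Consider the channel

$$Y_i=\sum_{j=1}^K H_{ij}V_j+Z_i,\qquad i=1,\dots,K.$$

The matrix H ∈ 𝔽^{K×K} is constant and known to all nodes. The noise is standard Gaussian, each input has average power at most P, and receiver i wants the message of transmitter i. Write C_Σ(P) for the sum capacity, and put

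$$\Lambda=\tfrac{\beta}{2}\log P,\qquad d=(K-1)(K-2),\qquad N=d-1 .$$

### Previous results

To my knowledge, the best bounds for K ≥ 3 and almost every H are

$$\tfrac K2\Lambda-o(\log P)\le C_\Sigma(P)\le \tfrac K2\Lambda+O(1).$$

The upper bound goes back to Høst-Madsen and Nosratinia [2]. The lower bound comes from the real interference alignment of Motahari, Oveis-Gharan, Maddah-Ali and Khandani [3]; see also [4]. Etkin and Ordentlich [5] proved a loss of degrees of freedom for rational matrices, which form a null set.

Cadambe and Jafar [6, Question 4], working with frequency-selective gains, asked whether the degrees-of-freedom approximation is accurate to O(1). They suggested that for single-antenna nodes the difference might be unbounded. Constant-gap approximations, outside an outage set, were later found for the X-channel [7] and the symmetric K-user channel [8]. The question remained open for generic constant gains, even for K = 3.

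A related problem concerns vector space schemes. Here the gains are real matrices H_{ij} = diag(H_{ij}^{(1)},…,H_{ij}^{(L)}) ⊗ I_T, and the LK² coefficients have a joint density. A scheme consists of subspaces U_i ⊂ ℝ^{LT} of common dimension (1−ε)LT/2 such that

$$H_{ii}U_i\cap\sum_{j\ne i}H_{ij}U_j=\{0\}\quad\text{for all } i. \tag{1}$$

The scheme of [6] gives ε = O_K(L^{−1/N}), as computed in [10]. Bresler and Tse [9] showed that this order is optimal for K = 3. For K ≥ 4, Li and Özgür [10] proved

$$\varepsilon\ge \frac1{20\sqrt L},\qquad \varepsilon\ge 2^{-17}\min\{L^{-1/4},\,2^{(K-2)(K-3)/4}L^{-1/2}\}.$$

They left open the gap between the exponents 1/2 and 1/N.

### New results

**Theorem 1.** Let K ≥ 3. For almost every H ∈ 𝔽^{K×K} there are c, C, P₀ > 0 such that, for all P ≥ P₀,

$$c(\log P)^{1-1/d}\;\le\;\tfrac K2\Lambda-C_\Sigma(P)\;\le\; C(\log P)^{1-1/d}.$$

The constants depend on H, and I do not determine a sharp constant.

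**Theorem 2.** There is an absolute c > 0 such that, for all K ≥ 3, L and T, almost surely every scheme satisfying (1) has

$$\varepsilon\ge \frac{c}{k^2L^{1/k}}\qquad\text{for every }1\le k\le N .$$

Hence the optimal ε is Θ_K(L^{−1/N}). Also, ε ≤ c/(2N²) requires L ≥ 2^N.

Both converses use the following inequality. Let X be a random vector in ℝ^ν with finite second moment and finite differential entropy h(X). Let X′ be an independent copy. For an invertible linear map g, define

$$\kappa(g)=2h(gX+X')-h(gX)-h(X).$$

**Theorem 3.** Let θ₁,…,θ_k be commuting invertible linear maps with κ(θ_l) ≤ D, and let r, b be positive integers. Let p ∈ ℤ[x₁,…,x_k] have degree less than r in each variable and coefficients of absolute value less than 2^b. Then

$$h(p(\theta)X+X')-h(X)\le 10^4\big(k^2rD+b\,\kappa(1)\big).$$

The bound is linear in r although p may have r^k monomials, and it does not depend on ν.

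### The idea

The opportunistic network decoupling of Shin, Mai, Jung and Yang [1] obtains suitable links by selection. From a pool of relays whose size is a power of the SNR, it successively selects those of least leakage. The residual interference is then at the noise level.

One step of our converse resembles this. Regard each integer polynomial in the N essential cross gains as the gain of a virtual relay. There are 2^{Θ(m^d)} such relays of degree and bit length at most m. The pool therefore has size P^{Θ(1)} when m ≍ (log P)^{1/d}. Successive least-leakage selection then produces a virtual relay that reproduces a *desired* link to within the noise.

By Theorem 3, a code within δ of KΛ/2 can carry only O(mδ) bits over such a link. But it must carry about Λ/2 bits, so δ ≳ Λ/m.

Apart from textbook information theory, the proof of Theorem 1 uses one external result, stated in Section 4.

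## 2. Entropy calculus

This section is a conditional form of the entropic Ruzsa calculus [11].

A *signal* is a random vector A ∈ ℝ^ν of finite second moment, together with side information U_A, such that h[A] := h(A | U_A) is finite. The signal gA has the same side information as A. In a sum of signals, the summands are always independent copies and their side information is pooled. Thus X+X differs from 2X.

Define

$$w(A,B)=h[A+B]-h[B]=I(A;A+B\mid U_A,U_B),\qquad \rho(A,B)=w(A,B)+w(B,A).$$

The first argument of w need not have finite entropy. Both w and ρ are unchanged when one invertible map is applied to both arguments.

Write A ≼ A′, and say that A *refines* A′, if (A′,U_{A′}) has the law of (A, f(U_A)) for some measurable f.

**Lemma 4.** For signals A, B, G and linear maps g, g′:

(a) w(A+G,B) = w(G,B) + w(A,B+G), and 0 ≤ w(A,B+G) ≤ w(A,B).

(b) w(A,B) ≤ w(A+G,B) ≤ w(A,B) + w(G,B). Also w(A,B) ≤ w(A,G) + w(G,B), so ρ satisfies the triangle inequality.

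(c) If A ≼ A′, then w(A,B) ≤ w(A′,B) ≤ w(A,B) + h[A′] − h[A], and w(B,A′) ≤ w(B,A).

(d) w((g+g′)A, B+G) ≤ w(gA,B) + w(g′A,G).

*Proof.* The identity in (a) telescopes, and the inequality is data processing. The first claim of (b) follows from (a). For the second,

$$w(A,B)\le w(A+G,B)=w(G,B)+w(A,B+G)\le w(G,B)+w(A,G).$$

All of (c) follows from

$$0\le h[A'+B]-h[A+B]=I(A+B;U_A\mid f(U_A),U_B)\le I(A;U_A\mid f(U_A))=h[A']-h[A].$$

For (d), observe the same A through gA+B and g′A+G. The observations are conditionally independent given A and the side information. Their joint information about A is therefore at most the right-hand side. Adding the observations cannot increase it. ∎

Regard X as a signal without side information, so that κ(g) = ρ(gX,X).

**Lemma 5.** For invertible g, g′,

$$\kappa(gg')\le\kappa(g)+\kappa(g'),\qquad \kappa(\pm1)\le2\kappa(g),\qquad \kappa(2)\le3\kappa(1).$$

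*Proof.* The first bound and κ(1) ≤ 2κ(g) follow from invariance and the triangle inequality. For independent copies X, X′, X″,

$$h(X-X')+h(gX'')\le h(X-X',\,X+gX'')=h(X'+gX'',\,X+gX'')\le 2h(X+gX'').$$

This gives κ(−1) ≤ 2κ(g). Finally, since h[2X] ≥ h[X], Lemma 4 gives

$$w(X,2X)\le w(2X,X)\le w(X,X)+w(2X,X+X)\le 3w(X,X).\qquad∎$$

## 3. Proof of Theorem 3

### Two operations on signals

Let (A₀,U₀) and (A₁,U₁) be independent copies of a signal A, and let g be invertible. Define:

- the *extension* 𝖤_gA, which is A₀+gA₁ with side information (U₀,U₁);
- the *contraction* 𝖢_gA, which is A₀ with side information (U₀, U₁, A₀+gA₁).

This is Arıkan's polar transform [12] with a multiplier. It is also an entropic version of the subspace operations in [10]. The chain rule gives

$$h[\mathsf E_gA]+h[\mathsf C_gA]=h[A]+h[gA]. \tag{2}$$

In particular, both operations produce signals.

**Lemma 6.** ρ(𝖤_gA, X) + ρ(𝖢_gA, X) ≤ 2ρ(A,X) + κ(g).

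*Proof.* We have 𝖤_gA + 𝖤_gB = 𝖤_g(A+B) and 𝖢_gA + 𝖢_gB ≼ 𝖢_g(A+B). Subtracting (2) for B from (2) for A+B gives

$$w(\mathsf E_gA,\mathsf E_gB)+w(\mathsf C_gA,\mathsf C_gB)\le 2w(A,B). \tag{3}$$

This is a form of the fibring inequality of [13]. By Lemma 4 and (2),

$$\begin{aligned}
w(\mathsf E_gA,X)&\le w(\mathsf E_gA+gX,X)=w(\mathsf E_gA,\mathsf E_gX)+w(gX,X),\\
w(\mathsf C_gA,X)&\le w(\mathsf C_gA,\mathsf C_gX),\\
w(X,\mathsf E_gA)&\le w(\mathsf E_gX,\mathsf E_gA),\\
w(X,\mathsf C_gA)&\le w(\mathsf C_gX,\mathsf C_gA)+w(X,gX).
\end{aligned}$$

The last line uses h[X] − h[𝖢_gX] = w(X,gX). Add the four lines and apply (3) twice. ∎

For a word ω in these operations, let X^ω be the result of applying its letters to X in order. Fix multipliers a₁,…,a_τ. Choose the t-th letter to be 𝖤_{a_t} or 𝖢_{a_t} by independent fair coins. Iterating Lemma 6 gives

$$\mathbb E\,\rho(X^\omega,X)\le\kappa(1)+\tfrac12\sum_t\kappa(a_t). \tag{4}$$

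The next lemma has known analogues for subspaces [10] and for polar codes [14].

**Lemma 7.** Both operations preserve ≼. Suppose g and g′ commute. Then 𝖤_g commutes with 𝖤_{g′}, and 𝖢_g commutes with 𝖢_{g′}, up to equivalent side information. Moreover,

$$\mathsf E_g\mathsf C_{g'}A\preccurlyeq \mathsf C_{g'}\mathsf E_gA .$$

*Proof.* The first claim follows from the definitions. Take four independent copies A_{uv}, with u,v ∈ {0,1}, and condition throughout on their side information. Put B_{uv} = g^u g′^v A_{uv}.

Two extensions, in either order, give the sum of the array (B_{uv}).

Two contractions give B₀₀ conditioned on three of the four row and column sums. Any three of these determine the fourth, so the order does not matter.

Finally, both 𝖤_g𝖢_{g′}A and 𝖢_{g′}𝖤_gA have underlying vector B₀₀+B₁₀. The former is conditioned on B₀₀+B₀₁ and B₁₀+B₁₁. The latter is conditioned only on their sum. ∎

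Thus moving an extension later in a word, or a contraction earlier, refines the result.

### Multilinear polynomials

**Proposition 8.** Let g₁,…,g_u be commuting invertible maps, with u ≥ 1. Let ℓ₁,…,ℓ_u be positive integers with Σ 1/ℓ_s ≤ 1. Put g_S = ∏_{s∈S} g_s. For any family 𝒮 of subsets of {1,…,u}, the map q = Σ_{S∈𝒮} g_S satisfies

$$w(-qX,X)\le 40\sum_s\ell_s\kappa(g_s).$$

*Proof.* **Step 1: choosing an auxiliary signal.** Form a random word ω with 2u blocks. For each s ≤ u, block s has multiplier g_s and block u+s has multiplier −1. Each of these two blocks has ℓ_s−1 letters, chosen by independent fair coins.

Obtain ω′ from ω by inserting one extra extension into each of the first u blocks. Obtain ω″ from ω by inserting one extra contraction into each of the last u blocks. All insertion positions are uniform and independent. With A = X^ω, Lemma 7 gives

$$\mathsf E_{g_u}\cdots\mathsf E_{g_1}A\preccurlyeq X^{\omega'},\qquad X^{\omega''}\preccurlyeq \mathsf C_{-1}^{\,u}A. \tag{5}$$

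Consider a block that has length ℓ after an insertion. A given outcome containing z copies of the inserted letter has probability z/(ℓ2^{ℓ−1}). Its density with respect to the uniform law is therefore 2z/ℓ. Under the uniform law, this density has second moment 1+1/ℓ.

So each of ω′ and ω″ has a density, with respect to the uniform law on words with its multipliers, whose second moment is at most ∏(1+1/ℓ_s) ≤ e.

By Lemma 5, the right side of (4) is at most M := 3.5 Σ ℓ_s κ(g_s) for either sequence of multipliers. Cauchy–Schwarz now gives

$$\mathbb E\Big[\sqrt{\rho(X^{\omega'},X)}+\sqrt{\rho(X^{\omega''},X)}\Big]\le2\sqrt{eM}.$$

Fix an outcome for which the bracket is at most this bound. By (5) and Lemma 4(c),

$$w(\mathsf E_{g_u}\cdots\mathsf E_{g_1}A,\,X)+w(X,\,\mathsf C_{-1}^{\,u}A)\le4eM\le40\sum_s\ell_s\kappa(g_s). \tag{6}$$

**Step 2: a genie argument.** Take independent copies A_S of A, one for each S ⊂ {1,…,u}, independent of X and X′. Let U be their pooled side information. Using the same X throughout, put

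$$W=(X+A_S)_S,\qquad Y=X'-qX .$$

Then

$$w(-qX,X)=I(X;Y\mid U)\le I(X;W\mid U)+I(X;Y\mid W,U).$$

By induction on u, the signal 𝖢_{−1}^u A is A_∅ conditioned on U and all the differences A_S − A_∅. Knowing W is equivalent to knowing these differences and X+A_∅. The differences and U are independent of X, so

$$I(X;W\mid U)=w(X,\mathsf C_{-1}^{\,u}A).$$

Next, Y + Σ_{S∈𝒮} g_S W_S = X′ + Σ_{S∈𝒮} g_S A_S. Therefore

$$\begin{aligned}
I(X;Y\mid W,U)&=h\Big(X'+\sum_{S\in\mathcal S}g_SA_S\,\Big|\,W,U\Big)-h(X')\\
&\le h\Big(X'+\sum_{\text{all }S}g_SA_S\,\Big|\,U\Big)-h(X')
= w(\mathsf E_{g_u}\cdots\mathsf E_{g_1}A,\,X).
\end{aligned}$$

Here we first dropped the conditioning on W and then added independent summands. Now (6) completes the proof. ∎

### Deduction of Theorem 3

First suppose r = 2^y and b = 2^z. Use the following multipliers and weights.

| Multiplier | Range | Weight ℓ |
|---|---|---|
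| −1 | | 3 |
| 2^{2^i} | 0 ≤ i < z | 6(z−i)² |
| θ_l^{2^i} | 1 ≤ l ≤ k, 0 ≤ i < y | 6k(y−i)² |

The reciprocal weights sum to at most 1/3 + π²/18 < 1.

Expand the absolute values of the coefficients of −p in binary, and then expand all exponents in binary. This writes −p(θ) as a sum of products g_S over distinct subsets S of the multipliers.

Lemma 5 gives κ(g^{2^i}) ≤ 2^i κ(g). Since Σ_{t≥1} t²2^{−t} = 6,

$$\sum_s\ell_s\kappa(g_s)\le 3\kappa(-1)+36b\,\kappa(2)+36k^2rD\le114\,b\,\kappa(1)+36k^2rD .$$

Apply Proposition 8. Rounding general r and b up to powers of two costs at most a factor 2, and 2·40·114 < 10⁴. ∎

## 4. Normal form and selection

### Normal form

Assume all gains are nonzero. The links (1,j) and (i,1) for i,j ≥ 2, together with (2,3), form a spanning tree of the bipartite graph of receivers and transmitters. By scaling rows and columns we may arrange

$$H_{1j}=H_{i1}=H_{23}=1\qquad(i,j\ge2).$$

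Call the remaining N cross gains θ = (θ₁,…,θ_N), and call the direct gains μ₁,…,μ_K.

The original capacity lies between the normalized capacities at two constant multiples of P. For fixed gains on the tree, normalization multiplies each other gain by a nonzero constant, so null sets pull back to null sets. It therefore suffices to prove Theorem 1 for almost every (θ,μ).

**Lemma 9.** Let ρ be symmetric, satisfy the triangle inequality, and be invariant under common dilations. Suppose ρ(H_{ij}X_j, H_{ik}X_k) ≤ D for all distinct i, j, k. Then ρ(X₁,X₃) ≤ D, and ρ(θ_l X₁, X₁) ≤ 3D for every l.

*Proof.* Receiver 2 gives ρ(X₁,X₃) ≤ D. Receiver 1 then gives ρ(X₁,X_j) ≤ 2D for all j ≥ 2. If θ_l = H_{ij}, receiver i gives ρ(X₁,θ_l X_j) ≤ D. Add ρ(θ_l X_j, θ_l X₁) ≤ 2D. ∎

### The arithmetic input

For a nonzero integer polynomial p, define its *size* t(p) = deg p + log‖p‖₁, where ‖p‖₁ is the sum of the absolute values of its coefficients. Then t(pq) ≤ t(p)+t(q). Put t(0) = 0.

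**Theorem (Amoroso [15] for ℂ; Mikhailov [16] for ℝ).** For almost every θ ∈ 𝔽^N there is γ > 0 such that

$$|p(\theta)|\ge2^{-\gamma\,t(p)^{N+1}}\quad\text{for all nonzero }p\in\mathbb Z[x_1,\dots,x_N]. \tag{7}$$

The usual statement measures size by the degree plus the natural logarithm of the largest absolute coefficient. That quantity is at most t(p). The real case N = 1 is already in [17].

Fix θ satisfying (7), with θ₁ ∉ ℝ if 𝔽 = ℂ. Recall that N+1 = d. In Sections 4–6, implied constants may depend on the channel, but not on P, the block length or the code.

**Lemma 10 (selection).** Fix μ ∈ 𝔽. For every integer s ≥ 1 there is an integer polynomial p with

$$t(p)=O(s^{1/d}),\qquad |p(\theta)-\mu|=O(2^{-s}).$$

*Proof.* **Least leakage in one pool.** Consider the polynomials of degree less than m in each variable with integer coefficients in [0,2^m). There are 2^{m^d} of them, and their values at θ lie in a ball of radius 2^{O(m)}.

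Select two whose values are closest, and let q_m be their difference. Then t(q_m) = O(m). By volume, |q_m(θ)| ≤ 2^{O(m)−m^d/β}. Together with (7), this gives constants 0 < a < a′ and m₀ such that

$$a\,m^d\le-\log|q_m(\theta)|\le a'm^d\qquad(m\ge m_0).$$

**Reaching a prescribed level.** For each integer i ≥ 0 we construct f_i with

$$t(f_i)=O(i^{1/d}),\qquad 2^{-i}\le|f_i(\theta)|\le 2^{a'm_0^d}\,2^{-i}. \tag{8}$$

Start with the polynomial 1 and remainder x = i. While x ≥ a′m₀^d, take m = ⌊(x/a′)^{1/d}⌋, multiply the polynomial by q_m, and replace x by x + log|q_m(θ)|.

The new remainder lies between 0 and (1 − a/(2^d a′))x. The factor just used has size O(x^{1/d}). The sizes are thus dominated by a geometric series with sum O(i^{1/d}). At termination the product has modulus 2^{−i+x} with 0 ≤ x < a′m₀^d. This proves (8).

**Successive cancellation.** Let Γ = ℤ if 𝔽 = ℝ, and Γ = ℤ+ℤθ₁ if 𝔽 = ℂ. In both cases Γ is a lattice in 𝔽.

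Put e_{−1} = μ. For i = 0,…,s, choose λ_i ∈ Γ nearest to e_{i−1}/f_i(θ), and set e_i = e_{i−1} − λ_i f_i(θ). By (8), |e_i| = O(2^{−i}) and |λ_i| = O(1).

View each λ_i as an integer polynomial of bounded size. Then p = Σ_{i≤s} λ_i f_i has size O(s^{1/d} + log s) = O(s^{1/d}), and μ − p(θ) = e_s. ∎

## 5. The converse in Theorem 1

Let (R₁,…,R_K) be achievable, and put

$$\delta=1+\max\Big\{0,\ \tfrac K2\Lambda-\sum_iR_i\Big\}.$$

By Fano's inequality, for some block length n there are independent inputs V_j ∈ 𝔽^n with 𝔼‖V_j‖² ≤ nP and nR_i ≤ I(V_i;Y_i) + n. Put X_j = V_j + Z′_j, with fresh standard Gaussian vectors Z′_j. These are signals in ℝ^{βn}, on which the scalars of 𝔽 act as commuting linear maps.

**Step 1: a good code is aligned.** Let Z be standard Gaussian and independent of a vector V of finite second moment. As σ grows, h(V+σZ) is nondecreasing and I(V;V+σZ) is nonincreasing. Hence

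$$|h(V+\sigma Z)-h(V+Z)|\le\beta n|\log\sigma|. \tag{9}$$

So h(Σa_jX_j) = h(Σa_jV_j+Z) + O(n) for each fixed nonzero vector (a_j). It follows that

$$nR_i\le w\Big(\mu_iX_i,\sum_{j\ne i}H_{ij}X_j\Big)+O(n),\qquad nR_j\le h(X_j)+O(n). \tag{10}$$

The second bound uses I(V_j;Y_j) ≤ I(V_j; μ_jV_j+Z).

The Gaussian maximum entropy bound gives h(Σ_j H_{ij}X_j) ≤ nΛ + O(n). By the first bound in (10), for distinct i, j, k,

$$h(H_{ij}X_j+H_{ik}X_k)\le n(\Lambda-R_i)+O(n). \tag{11}$$

The left side is at least h(X_j) − O(n). Thus the slacks σ_{ij} = Λ−R_i−R_j are at least −O(1). Their sum over unordered pairs is at most (K−1)δ, so each is O(δ) in absolute value. Since 2R_i = Λ − σ_{ij} − σ_{ik} + σ_{jk},

$$R_i=\Lambda/2+O(\delta). \tag{12}$$

By (10)–(12),

$$\rho(H_{ij}X_j,H_{ik}X_k)\le n(2\Lambda-2R_i-R_j-R_k)+O(n)=O(n\delta).$$

Set X = X₁. Lemmas 9 and 5 show that ρ(X,X₃), κ(1) and all the κ(θ_l) are O(nδ).

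**Step 2: the desired link carries about Λ/2 bits.** Since H₁₃ = 1, (10) and Lemma 4 give

$$nR_1\le w(\mu_1X,X_3)+O(n)\le w(\mu_1X,X)+O(n\delta).$$

Hence, by (12),

$$n\Lambda/2\le w(\mu_1X,X)+O(n\delta). \tag{13}$$

**Step 3: a virtual relay reproduces that link.** By Lemma 10, select p with t(p) = O(Λ^{1/d}) whose leakage ξ = μ₁ − p(θ) satisfies |ξ|²P = O(1). Theorem 3 gives

$$w(p(\theta)X,X)=O(n\delta\Lambda^{1/d}).$$

The Gaussian maximum entropy bound gives w(ξX,Z) = O(n), and (9) gives w(Z,X) = O(n). By Lemma 4(b) and (d),

$$\begin{aligned}
w(\mu_1X,X)&\le w(\mu_1X,X+Z)+w(X+Z,X)\\
&\le w(p(\theta)X,X)+w(\xi X,Z)+w(X,X)+w(Z,X)=O(n\delta\Lambda^{1/d}).
\end{aligned}$$

Comparison with (13) yields δ ≥ cΛ^{1−1/d}. For large P this is the left inequality of Theorem 1. ∎

This argument applies to all nonzero direct gains.

## 6. Achievability in Theorem 1

We use real interference alignment [3] with two changes. First, the coefficient ranges taper with the degree, following Konyagin and Łaba's construction of sets with small sums of transcendental dilates [18]. (Conlon and Lim [19] proved that construction essentially optimal for finite sets of reals.) Second, we superpose a bounded number of constellations, with selected scale factors.

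**Constellations.** Let Q_m be the set of integer polynomials

$$\sum_{a\in\mathbb Z_{\ge0}^N,\ |a|<m}q_ax^a,\qquad 0\le q_a<2^{m-|a|},$$

where |a| = Σa_l. Then

$$\Phi(m):=\log|Q_m|=\binom{m+N}{d}\ge \frac{m^d}{d!},\qquad \Phi(m+1)-\Phi(m)=O(m^N).$$

Also x_l Q_m ⊂ Q_{m+1} and Q_m+Q_m ⊂ Q_{m+1}.

**A weak separation bound.** For almost every (μ₁,…,μ_K) there is γ′ such that

$$|p(\theta)+\mu_iq(\theta)|>2\cdot2^{-\gamma'k^d} \tag{14}$$

for all i, all k ≥ 1, and all nonzero pairs (p,q) ∈ (Q_k−Q_k)².

Indeed, these polynomials have size O(k), so (7) covers the case q = 0. For q ≠ 0, (7) shows that the μ_i violating (14) lie in a ball of radius 2^{O(k^d)−γ′k^d}. There are 2^{O(k^d)} pairs. For large γ′, Borel–Cantelli gives (14) for all but finitely many k. Almost surely none of the expressions vanishes, so increasing γ′ covers the remaining k.

**Selecting scale factors.** Put M = m+K. Let B be the set of integer polynomials supported on |a| < M with coefficients in [−2^{M−|a|}, 2^{M−|a|}). Then

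$$Q_M-Q_M\subset B\subset Q_{M+1}-Q_{M+1},\qquad \log|B|\le\Phi(M+1).$$

For k ≤ M, the set B² is a disjoint union of translates of Q_k². By (14), each translate contains at most one pair with |p(θ)+μ_i q(θ)| ≤ 2^{−γ′k^d}.

Fix i and draw J independent uniform pairs (p_u,q_u) from B². Put z_u = p_u(θ)+μ_i q_u(θ) and ζ = max_u |z_u|. Then

$$\Pr(\zeta\le2^{-\gamma'k^d})\le2^{-2J\Phi(k)}\qquad(1\le k\le M).$$

Moreover, ζ > 2^{−γ′(M+1)^d} unless every pair is zero. Thus, for a sufficiently large constant J,

$$\mathbb E[\zeta^{-\beta};\,\zeta>0]\le2^{\beta\gamma'}+\sum_{k\ge1}2^{\beta\gamma'(k+1)^d-2J\Phi(k)}=:C_1<\infty .$$

Neither J nor C₁ depends on m.

Now draw α₁,…,α_J independently and uniformly from the unit ball of 𝔽. For a fixed nonzero tuple, conditioning on all the α_u except one with |z_u| = ζ gives

$$\Pr\Big(\Big|\sum_u\alpha_uz_u\Big|<\eta\Big)\le(\eta/\zeta)^\beta .$$

A union bound over all receivers and all nonzero tuples gives total probability at most KC₁η^β|B|^{2J}. Choose η so that this equals 1/2. We can then fix α such that

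$$\Big|\sum_u\alpha_u\big(p_u(\theta)+\mu_iq_u(\theta)\big)\Big|\ge\eta \tag{15}$$

for every i and every nonzero tuple in B^{2J}. Here β log(1/η) ≤ 2JΦ(M+1) + O(1).

**The code.** Transmitter j uses the input distribution

$$V_j=\eta^{-1}\sum_{u=1}^J\alpha_u\,q_{ju}(\theta),$$

with the q_{ju} independent and uniform in Q_m. Each cross gain is 1 or some θ_l. The noiseless output at receiver i is therefore

$$\eta^{-1}\sum_u\alpha_u\big(p_u(\theta)+\mu_iq_{iu}(\theta)\big),\qquad p_u\in Q_M .$$

By (15), distinct tuples (p_u,q_{iu})_u give points at distance at least 1. In particular, V_i has Shannon entropy JΦ(m).

The output Y_i, together with the noise rounded to a grid of side 1/4, determines the tuple and hence V_i. The rounded noise has entropy O(1). So

$$I(V_i;Y_i)\ge J\Phi(m)-O(1).$$

These rates are simultaneously achievable by random coding, with each receiver treating interference as noise.

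Since |V_j| ≤ 2^{O(m)}/η, the power constraint holds whenever 2JΦ(m) + C₂m^N ≤ Λ, for a suitable constant C₂. Take the largest such m. Then m = O(Λ^{1/d}), and maximality gives JΦ(m) ≥ Λ/2 − O(m^N). Hence

$$C_\Sigma(P)\ge\tfrac K2\Lambda-O(\Lambda^{N/d}).$$

As N/d = 1−1/d, this completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Put ν = LT, and normalize each of the L subchannels as in Section 4. The θ_l and μ_i become commuting invertible diagonal matrices, whose L values have a joint density.

For subspaces, let ρ₀(U,U′) = 2dim(U+U′) − dim U − dim U′. This is a metric invariant under invertible maps. For distinct i, j, j′, condition (1) gives

$$\dim(H_{ij}U_j+H_{ij'}U_{j'})\le(1+\varepsilon)\nu/2,$$

so these two subspaces are at distance at most 2εν. With U = U₁, Lemma 9 gives

$$\rho_0(U,U_3)\le2\varepsilon\nu,\qquad\rho_0(\theta_lU,U)\le6\varepsilon\nu .$$

Apply Theorem 3 to X = σG+Z, where G and Z are independent standard Gaussians on U and on ℝ^ν. As σ → ∞, for every fixed linear map g,

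$$h(gX+X')=\dim(U+gU)\log\sigma+O(1).$$

So κ(θ_l)/log σ → ρ₀(θ_lU,U), while κ(1)/log σ → 0. For every integer polynomial p in k variables, of degree less than r in each, we obtain

$$\dim\big(U+p(\theta_1,\dots,\theta_k)U\big)-\dim U\le6\cdot10^4\,k^2r\,\varepsilon\nu. \tag{16}$$

The bound does not depend on the coefficients. It extends to rational coefficients by scaling, and to real coefficients by lower semicontinuity of rank.

Take r = ⌈L^{1/k}⌉. Consider the matrix that evaluates the r^k monomials at L points of ℝ^k. It has rank L when the points are distinct members of {1,…,r}^k. Some L×L minor is therefore a nonzero polynomial in the points, and the rank is L almost surely. Hence μ₁ = p(θ₁,…,θ_k) for some real polynomial p covered by (16).

Condition (1) at receiver 1 gives μ₁U ∩ U₃ = {0}. Thus

$$\begin{aligned}
\frac{(1-\varepsilon)\nu}{2}&=\dim(\mu_1U+U_3)-\dim U_3\\
&\le\big[\dim(\mu_1U+U)-\dim U\big]+\big[\dim(U+U_3)-\dim U_3\big]\\
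&\le(6\cdot10^4k^2r+1)\,\varepsilon\nu .
\end{aligned}$$

Since r ≤ 2L^{1/k}, the theorem follows. ∎

## References

1. W.-Y. Shin, V. V. Mai, B. C. Jung, H. J. Yang, Opportunistic network decoupling with virtual full-duplex operation in multi-source interfering relay networks, arXiv, 2016.
2. A. Høst-Madsen, A. Nosratinia, The multiplexing gain of wireless networks, ISIT 2005.
3. A. S. Motahari, S. Oveis-Gharan, M. A. Maddah-Ali, A. K. Khandani, Real interference alignment: exploiting the potential of single antenna systems, IEEE Trans. Inf. Theory 60 (2014).
4. Y. Wu, S. Shamai, S. Verdú, Information dimension and the degrees of freedom of the interference channel, IEEE Trans. Inf. Theory 61 (2015).
5. R. Etkin, E. Ordentlich, On the degrees-of-freedom of the K-user Gaussian interference channel, arXiv:0901.1695.
6. V. R. Cadambe, S. A. Jafar, Interference alignment and the degrees of freedom for the K user interference channel, arXiv:0707.0323.
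7. U. Niesen, M. A. Maddah-Ali, Interference alignment: from degrees-of-freedom to constant-gap capacity approximations, arXiv:1112.4879.
8. O. Ordentlich, U. Erez, B. Nazer, The approximate sum capacity of the symmetric Gaussian K-user interference channel, arXiv:1206.0197.
9. G. Bresler, D. Tse, 3 user interference channel: degrees of freedom as a function of channel diversity, Allerton 2009.
10. C. T. Li, A. Özgür, Channel diversity needed for vector space interference alignment, IEEE Trans. Inf. Theory 62 (2016), arXiv:1402.5326.
11. M. Madiman, I. Kontoyiannis, Entropy bounds on abelian groups and the Ruzsa divergence, arXiv:1508.04089.
12. E. Arıkan, Channel polarization, IEEE Trans. Inf. Theory 55 (2009).
13. W. T. Gowers, B. Green, F. Manners, T. Tao, On a conjecture of Marton, Ann. of Math. 201 (2025).
14. C. Schürch, A partial order for the synthesized channels of a polar code, ISIT 2016.
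15. F. Amoroso, Polynomials with high multiplicity, Acta Arith. 56 (1990), 345–364. See also S. V. Mikhailov, Transcendence type for almost all points of the m-dimensional complex space, Russian Math. Surveys 63 (2008), 375–377.
16. S. V. Mikhailov, Transcendence type for almost all points in real m-space, Sb. Math. 198:10 (2007).
17. Yu. V. Nesterenko, Order function for almost all numbers, Math. Notes 15 (1974), 234–240.
18. S. Konyagin, I. Łaba, Distance sets of well-distributed planar sets for polygonal norms, Israel J. Math. 152 (2006).
19. D. Conlon, J. Lim, Sums of transcendental dilates, Bull. London Math. Soc. 55 (2023).
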